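\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\lel}{\lessapprox}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\matr}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\vect}[2]{\begin{pmatrix}#1\\#2\end{pmatrix}}

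\begin{document}
\title[Entropy shocks in random-mass chains]{Entropy shocks in anharmonic chains with random masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive entropy solutions of the inviscid Burgers equation, beyond the
formation of shocks, from Newton's equations for a
Fermi--Pasta--Ulam--Tsingou chain with iid masses. The dynamics has no
noise and no friction. A disturbance of width $L$ and amplitude
$L^{-\alpha}$, with $3/4<\alpha<1$, is followed for times of order
$L^{1+\alpha}$. For almost every sequence of masses, the two outgoing
waves converge strongly to the entropy solutions determined by the initial
stretch and momentum profiles. Apart from bounds on their energy and
support, the initial data need only converge weakly, and they may depend
on the masses in any way. The proof combines low-frequency estimates for
forced random transfer equations with an energy identity in the frame of
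the wave. The law of the masses may be singular.
\end{abstract}
\maketitle

\section{Introduction and main results}
\label{sec:intro}
In 1944 von Neumann \cite{vN} proposed to describe shock waves by a
frictionless chain of masses and anharmonic springs. He expected that the
oscillations behind a shock would play the part of heat, and that local
averages would converge to the physical solution of the continuum
equations. Lax \cite{Lax} argued that this is wrong. The oscillations form
a dispersive shock, as in the zero-dispersion limit of the
Korteweg--de Vries equation \cite{LL} and in the Toda lattice \cite{VDO},
and they alter the averaged equations. Derivations of nonlinear hyperbolic
equations from anharmonic chains commonly add noise to the dynamics. They
then reach smooth solutions \cite{BO} or, with an artificial viscosity,
weak solutions \cite{Fritz}.

Unequal masses offer a mechanism that stays within Hamiltonian mechanics.
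Short waves are scattered by the disorder and cannot keep up with a sound
front. We ask whether this selects the entropy solution, and we prove that
it does for weak shocks in a range of power-law scalings.

\subsection{The random-mass chain}
The stretches $r_n$ and velocities $v_n$, $n\in\Z$, evolve by
\begin{equation}\label{eq:chain}
 \dot r_n=v_{n+1}-v_n,\qquad m_n\dot v_n=V'(r_n)-V'(r_{n-1}).
\end{equation}
The potential is of class $C^4$ near zero, with
\begin{equation}\label{eq:potential}
 V(r)=\tfrac12r^2+\tfrac\beta3r^3+O(r^4),\qquad\beta\ne0 .
\end{equation}
The masses satisfy
\begin{equation}\label{eq:law}
 m_n\text{ iid},\qquad 0<m_-\le m_n\le m_+<\infty,\qquad
 \E m_0=1,\qquad\Var(m_0)>0 .
\end{equation}
The sum of the site energies $e_n=\frac12m_nv_n^2+V(r_n)$ is conserved,
and small data in $\ell^2$ give global solutions. The normalizations make
the speed of sound equal to one.

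\subsection{Earlier work and the shock problem}
For the harmonic chain with random masses, Bernardin--Huveneers--Olla
\cite{BHO} proved the Euler limit, and McGinnis--Wright \cite{MW1} proved
an almost-sure long-wave approximation. In both works the limit is linear
and the time is of the order of the wavelength. For anharmonic springs,
McGinnis--Wright \cite{MW2} obtained a KdV limit when the mass
fluctuations are second differences of iid variables, a condition that
suppresses backscattering. For iid masses they observed strong attenuation
numerically and did not expect a KdV limit. Hupkes and collaborators
\cite{HMWW} derived the attenuation of a solitary wave formally, for weak
iid disorder.

That backscattering acts on a front like a viscosity goes back to
O'Doherty--Anstey \cite{ODA}; see \cite{FGPS} for the linear theory.
Fouque--Garnier--Nachbin \cite{FGN} carried this idea to nonlinear waves
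in a weakly random continuum. Their asymptotic analysis leads to a viscous
Burgers equation when attenuation and steepening are of the same order,
and it is the closest precedent for the mechanism studied here. The shock
problem concerns a different regime, in which the ratio of steepening to
attenuation grows like a power of the wavelength. A Gr\"onwall comparison
with a viscous profile then loses the exponential of that power.

Our starting point is the work of Nakano--Xia \cite{NX} on quantum
transport for random mosaic operators. Near a parabolic critical energy,
they control normalized transfer products by a stopped martingale up to
the localization length, and they use Lyapunov growth beyond it. On the
resulting good event they obtain a deterministic observation inequality,
which needs no independence between the solution and the medium. The
acoustic threshold of \eqref{eq:chain} is parabolic as well. We prove
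observation inequalities there for transfer equations with an arbitrary
forcing, and take the forcing to be the anharmonic term.

\subsection{Entropy solutions and the main result}
Let $L\to\infty$ through the integers, fix $\alpha$, and define the scales
of amplitude, time and energy by
\begin{equation}\label{eq:scales}
 \varepsilon=L^{-\alpha},\qquad T=L/\varepsilon,\qquad
 \En=\varepsilon^2L .
\end{equation}
We consider initial data, depending on $L$, such that for some fixed $R$
\begin{equation}\label{eq:data1}
 r_n(0)=v_n(0)=0\quad(|n|>RL),\qquad
 \sum_n\bigl(r_n(0)^2+v_n(0)^2\bigr)\le R\En,
\end{equation}
and such that, weakly in $L^2(\R,dX)$,
\begin{equation}\label{eq:data2}
 \frac{r_n(0)\mp m_nv_n(0)}{2\varepsilon}\bigg|_{n=\lfloor XL\rfloor}
 \rightharpoonup u_0^\pm(X).
\end{equation}
Let $u^\pm(\tau,X)$ be the entropy solutions of
\begin{equation}\label{eq:burgers}
 \partial_\tau u^\pm\pm\tfrac\beta2\,\partial_X(u^\pm)^2=0,
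 \qquad u^\pm(0,\cdot)=u_0^\pm .
\end{equation}
Thus $p=\pm\beta u^\pm$ is given in terms of $p_0=\pm\beta u_0^\pm$ by the
Lax--Oleinik formula
\begin{equation}\label{eq:hopflax}
 p=\partial_Xh,\qquad
 h(\tau,X)=\min_{Y\in\R}
 \Bigl\{\int_{-\infty}^Yp_0+\frac{(X-Y)^2}{2\tau}\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:potential} and \eqref{eq:law}. For almost every sequence
of masses the following holds. For every $\alpha\in(3/4,1)$, all initial
data satisfying \eqref{eq:data1} and \eqref{eq:data2}, and both signs,
\begin{equation}\label{eq:main}
 \varepsilon^{-1}\bigl(r_n(\tau T),v_n(\tau T)\bigr)
 \Big|_{n=\lfloor\pm\tau T+XL\rfloor}
 \longrightarrow\bigl(u^\pm(\tau,X),\mp u^\pm(\tau,X)\bigr)
\end{equation}
strongly in $L^2_{\rm loc}([0,\infty)\times\R)$ as $L\to\infty$.
\end{theorem}

The theorem covers the formation and interaction of any number of shocks.
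The exceptional set of masses does not depend on the data. A fixed
fraction of the initial energy may lie in microscopic oscillations of any
form. Strong convergence says that neither these oscillations nor those
created by the shocks travel with the wave. The waves therefore lose
energy, although the chain does not.

\begin{corollary}\label{cor:energy}
In the setting of Theorem~\ref{thm:main}, for every $\tau_*>0$ and all
sufficiently large $K$,
\[
 \En^{-1}\sum_{|n\mp\tau T|\le KL}e_n(\tau T)
 \longrightarrow\int_\R u^\pm(\tau,X)^2\,dX
 \qquad\text{in }L^1(0,\tau_*).
\]
The limit is $O(\tau^{-1/2})$ as $\tau\to\infty$.
\end{corollary}

These are results on weak shocks. They do not treat an amplitude
independent of $L$, and they do not assert that the lost energy reaches
thermal equilibrium.

\subsection{The frequency scale and the two wave channels}
A wave of frequency $\omega\ll1$ is scattered over a length of order
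$\omega^{-2}$. We observe the solution in a window of width $W$, slightly
larger than $L$, that moves to the right at the speed of sound. The
dividing frequency is $\kappa=W^{-1/2}$. Waves above it are localized
within the window and carry little energy flux. Waves below it emit a
left-moving wave, whose size measures their time derivative. Both effects
remove energy from the window, so conservation of energy bounds both.

The nonlinearity is controlled by the energy alone. At frequency $\kappa$,
energy $\En$ allows an amplitude $(\En\kappa)^{1/2}$. Steepening is
therefore slower than scattering when
\begin{equation}\label{eq:balance}
 \kappa(\En\kappa)^{1/2}\ll\kappa^2,\qquad\text{that is,}\qquad
 \En\ll\kappa .
\end{equation}
This is the condition $\alpha>3/4$. Well below $\kappa$ the right-moving
wave obeys a Burgers equation with viscosity $\nu=\Var(m_0)/8$ and a small
forcing. In macroscopic variables this viscosity is $\nu L^{\alpha-1}$,
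which tends to zero for $\alpha<1$.

Three further tools have classical sources. Exponential weights in a
moving frame were used by Kato \cite{Kato} for KdV and by Friesecke--Pego
\cite{FP} for the chain. The quartic estimate of
Proposition~\ref{prop:closure} is of the div--curl type in
\cite{Tartar,LPT}. The condition on the forcing in
Lemma~\ref{lem:inviscid} is the vanishing of the entropy cost studied in
\cite{BBMN}.

Section~\ref{sec:prelim} writes the chain as a forced transfer equation,
and Section~\ref{sec:products} contains the probabilistic estimates.
Section~\ref{sec:radiation} bounds the radiation in the moving window.
Section~\ref{sec:effective} derives the effective equation, and
Section~\ref{sec:limit} passes to the limit.

\section{Preliminaries and wave channels}
\label{sec:prelim}
The reflection $(m_n,r_n,v_n)\mapsto(m_{-n},r_{-n-1},-v_{-n})$ preserves
\eqref{eq:chain} and \eqref{eq:law}. We therefore treat only the upper
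sign. Fix $\tau_*>0$ and a rational $\delta$ with
$0<21\delta\le2\alpha-3/2$, and put
\begin{equation}\label{eq:parameters}
\begin{gathered}
 \Lambda=\log L,\quad W=L^{1+\delta},\quad\eta=W^{-1},\quad
 \kappa=\eta^{1/2},\quad\ell=\lceil L^{2\delta}W\rceil,\\
 \Omega=L^{-4\delta}\kappa,\qquad\omega_0=L^{-2\delta}\kappa,\qquad
 \omega_1=\Lambda^2\kappa .
\end{gathered}
\end{equation}
Then $\delta<1/42$, $\ell=o(T)$, and
\begin{equation}\label{eq:relations}
 \mu:=(\En/\kappa)^{1/2}\le L^{-10\delta},\qquad T\le L^2,\qquad
 T\sqrt\En=L^{3/2},\qquad\En W\ge1 .
\end{equation}
Throughout, $L$ is large. We write $x\lesssim y$ for $x\le Cy$ and
$x\lel y$ for $x\le C\Lambda^Cy$. Constants may depend on the law and on
$V,R,\alpha,\delta,\tau_*$.

\subsection{Transfer conventions}
Let $f_n=V'(r_n)$. Inverting this relation near zero gives
$r_n=f_n-N(f_n)$, where $N(0)=0$ and $N'(f)=2\beta f+O(f^2)$. The
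right-moving and left-moving amplitudes are
\[
 a_n=\tfrac12(f_{n-1}-v_n),\qquad b_n=\tfrac12(f_{n-1}+v_n).
\]
Local conservation of energy reads
\begin{equation}\label{eq:current}
 \dot e_n=J_n-J_{n+1},\qquad J_n=-f_{n-1}v_n=a_n^2-b_n^2 .
\end{equation}
For $w\in\C^2$ we write $J(w)=|w^{(1)}|^2-|w^{(2)}|^2$. Set
\[
 \xi_n=\tfrac12(m_n-1),\qquad\theta_n=1+\xi_n,\qquad
 t_0=0,\quad t_{n+1}-t_n=\theta_n,\qquad\nu=\tfrac12\E\xi_0^2 .
\]
The number $t_n$ is the travel time from the origin to site $n$.

We always write $z=\omega+i\eta$ with $\omega$ real, and
$\wh F=\int e^{izt}F(t)\,dt$. For the harmonic chain the transformed
equations are $\wh f_n=\wh f_{n-1}-izm_n\wh v_n$ and
$\wh v_{n+1}=\wh v_n-iz\wh f_n$. They map $(\wh a_n,\wh b_n)^t$ to
$(\wh a_{n+1},\wh b_{n+1})^t$ by
\begin{equation}\label{eq:M}
 M_n(z)=I+iz\matr{\theta_n}{-\xi_n}{\xi_n}{-\theta_n}
        -\frac{z^2m_n}2\matr{1}{-1}{-1}{1}.
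\end{equation}
This matrix has determinant one. For real $\omega$ it belongs to
$\mathrm{SU}(1,1)$, so $J(M_n(\omega)w)=J(w)$.

\subsection{The moving weight}
Conservation of energy and \eqref{eq:data1} give
\begin{equation}\label{eq:energy}
 \sum_n(r_n^2+v_n^2+f_n^2)\lesssim\En\quad(t\ge0),\qquad
 \sum_ne^{2|n|/L}e_n\lesssim\En\quad(0\le t\le L).
\end{equation}
The second bound follows from \eqref{eq:current},
$|J_n|\lesssim e_{n-1}+e_n$, and Gr\"onwall's inequality with truncated
weights.

Let $n_*=\lceil2\tau_*T\rceil$ and
$\mathcal I=[-2\ell,n_*+2\ell]\cap\Z$. Define
\[
 \lambda_n=
 \begin{cases}
 1/T,&3\ell<n<n_*,\\
 1/\ell,&\text{other }n\in\mathcal I,\\
 2\eta\theta_n,&n\notin\mathcal I,
 \end{cases}
 \qquad\varphi_0=1,\quad
 \frac{\varphi_{n+1}}{\varphi_n}=e^{2\eta\theta_n-\lambda_n}.
\]
The sequence $\varphi$ is bounded and changes at a rate $O(\eta)$. On
$\mathcal I$ it is comparable to $e^{2\eta t_n}$. We use the norm
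\[
 \norm F^2=\sum_n\varphi_n\int e^{-2\eta t}|F_n(t)|^2\,dt
 =\frac1{2\pi}\sum_n\varphi_n\int|\wh F_n|^2\,d\omega ,
\]
and the last expression also defines it for functions of $(n,\omega)$.

Choose a smooth nondecreasing $\chi$, equal to $0$ for $t\le0$ and to $1$
for $t\ge L/\Lambda$, with $\chi'\lesssim\Lambda/L$. Put
\[
 A_n=\chi a_n,\qquad B_n=\chi b_n,\qquad
 S_n=(S_n^{(1)},S_n^{(2)})=\chi'\,(r_n,m_nv_n).
\]
By \eqref{eq:energy} and Cauchy--Schwarz,
\begin{equation}\label{eq:S}
 \norm{e^{|n|/(2L)}S}^2\lel\En/L,\qquad
 \sum_k\norm{\mathbf1_{n=k}S}\lel\sqrt\En .
\end{equation}
The main quantity to be estimated is
\begin{equation}\label{eq:D}
 D^2=W\En+\norm B^2+\norm{\min\{1,|z|/\kappa\}\wh A}^2
     +\norm{(\lambda_n/\eta)^{1/2}(A,B)}^2 .
\end{equation}
It is finite by \eqref{eq:energy}. Since $\lambda_n\ge1/T$,
\begin{equation}\label{eq:full}
 \norm{(A,B)}^2\le T\eta D^2\le L^{1-\delta}D^2 .
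\end{equation}

\subsection{The nonlinear source}
Let $P$ be convolution in time with the probability density
$\Omega^2te^{-\Omega t}\mathbf1_{t>0}$. Its symbol
$\wh P=(1-iz/\Omega)^{-2}$ satisfies
\begin{equation}\label{eq:P}
 |\wh P|\le\min\{1,\Omega^2/|z|^2\},\qquad
 |1-\wh P|\lesssim\min\{1,|z|/\Omega\}.
\end{equation}

\begin{lemma}\label{lem:filter}
The filtered amplitude $u_n=PA_n$ satisfies
\[
 \sum_nu_n(t)^2\lesssim\En,\qquad|u_n(t)|\lesssim\mu\kappa,\qquad
 \norm{\dot u}\le\kappa D,\qquad\norm{A-u}\lesssim L^{4\delta}D .
\]
In particular, $\norm{\partial_tN(u)}\lesssim\mu\eta D$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:energy}. By \eqref{eq:chain},
$a_{n+1}-a_n=\frac12\partial_t(m_nv_n-r_n)$. Moving the time derivative
onto $\chi$ and the kernel of $P$ gives
$\sum_n(u_{n+1}-u_n)^2\lesssim\Omega^2\En$. Hence
$\sup_nu_n^2\le\sum_n|u_{n+1}^2-u_n^2|\lesssim\Omega\En\le\mu^2\kappa^2$.
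The other bounds follow from \eqref{eq:P} and \eqref{eq:D}.
\end{proof}

The unfiltered solution may concentrate its energy on a few sites. The
next lemma averages the resulting part of $N$ over a length $\kappa^{-1}$.
This is where \eqref{eq:balance} enters.

\begin{lemma}\label{lem:forced}
There is $G$ with $\norm G\lesssim L^{-6\delta}D$ such that
\[
 w_n=\vect{\wh A_n}{\wh B_n}+\frac{iz}2\wh G_n\vect{1}{-1}
 \quad\text{satisfies}\quad w_{n+1}=M_n(z)w_n+y_n ,
\]
where, uniformly for bounded $\omega$,
\begin{equation}\label{eq:y}
\begin{aligned}
 y_n={}&-\frac{iz}2\,\wh{N(u_{n+1})}\vect{1}{-1}
 +\frac12\vect{\wh S_n^{(1)}-\wh S_n^{(2)}}{-\wh S_n^{(1)}-\wh S_n^{(2)}}\\
 &+O\bigl(|z|(\kappa+|z|)|\wh G_n|+|z||\wh S_n|\bigr).
\end{aligned}
\end{equation}
Consequently, with $Z_n=|\wh G_n|+W|z\wh{N(u_{n+1})}|+W|\wh S_n|$,
\begin{equation}\label{eq:Z}
 |y_n|\lesssim(\eta+\omega^2)Z_n\ \text{ for bounded }\omega,\qquad
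 \norm Z^2\lel L^{-12\delta}D^2+W^2\En/L .
\end{equation}
\end{lemma}
\begin{proof}
Set $\rho_n=\chi N(f_n)-N(u_{n+1})$. Since $\chi f_n=A_{n+1}+B_{n+1}$,
\[
 |\rho_n|\lesssim(|f_n|+|u_{n+1}|)\,d_n,\qquad
 d_n=|B_{n+1}|+|A_{n+1}-u_{n+1}|+|f_n|\mathbf1_{0\le t\le L}.
\]
Lemma~\ref{lem:filter} and \eqref{eq:energy} give
$\norm d\lesssim L^{4\delta}D$. Define
$G_n=\sum_{j\ge0}(1-\kappa)^j\rho_{n-1-j}$, so that
$\rho_n=\kappa G_n+G_{n+1}-G_n$. At each time, Cauchy--Schwarz yields
\[
 G_n^2\lesssim\En\sum_{j\ge0}(1-\kappa)^{2j}d_{n-1-j}^2 .
\]
The weight changes at a rate $O(\eta)=o(\kappa)$. Summing gives
$\norm G\lesssim\mu\norm d\lesssim L^{-6\delta}D$.

Multiplying \eqref{eq:chain} by $\chi$, we find for
$v_n^\sharp=\chi v_n+\dot G_n$ that
\begin{align*}
 \chi f_n-\chi f_{n-1}&=m_n\dot v_n^\sharp-m_n\ddot G_n-S_n^{(2)},\\
 v_{n+1}^\sharp-v_n^\sharp
 &=\partial_t\bigl(\chi f_n-N(u_{n+1})-\kappa G_n\bigr)-S_n^{(1)} .
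\end{align*}
Replace $\partial_t$ by $-iz$, and take half the difference and half the
sum of $\chi f_{n-1}$ and $v_n^\sharp$. This gives \eqref{eq:y}. The
bounds \eqref{eq:Z} follow from Lemma~\ref{lem:filter} and \eqref{eq:S}.
\end{proof}

\section{Random cancellation and growth of transfer products}
\label{sec:products}
The estimates in this section concern only the masses. An event holds
\emph{with overwhelming probability} if its complement has probability
$O(L^{-k})$ for every $k$. All sites are restricted to $[-L^3,L^3]$.

We use the Azuma--Hoeffding inequality \cite{Azuma} in two forms. First,
suppose that $c_l$ is determined by the masses preceding site $l$ and that
$C_l$ is deterministic. Outside an event of probability
$Ce^{-c\Lambda^2}$,
\begin{equation}\label{eq:azuma}
 \Bigl|\sum_l\xi_lc_l\mathbf1_{|c_l|\le C_l}\Bigr|
 \le\Lambda\Bigl(\sum_lC_l^2\Bigr)^{1/2}.
\end{equation}
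The same holds with $\xi_l^2-2\nu$ in place of $\xi_l$. In particular,
with overwhelming probability,
\begin{equation}\label{eq:walk}
 |t_{n+j}-t_n-j|\le\Lambda\sqrt j\qquad\text{for all }n\text{ and }j\ge1 .
\end{equation}
Second, suppose that an event depending on $k$ consecutive masses is
attached to each of at least $\Lambda^2k/2$ consecutive starting sites,
and that each has probability at least $p>0$. Then a fraction at least
$p/2$ of these events occurs with overwhelming probability. Indeed the
events in each residue class modulo $k$ are independent. We call this the
\emph{counting bound}.

\subsection{Products below the localization length}
Remove the travel time from the backward products by setting
\[
 \Pi_{n,j}=e^{iz(t_{n+j}-t_n)}M_n(z)^{-1}\cdots M_{n+j-1}(z)^{-1},
 \qquad\Pi_{n,0}=I .
\]
If $w_{n+1}=M_n(z)w_n+y_n$, then $\wt w_n=e^{-izt_n}w_n$ and
$\wt y_n=e^{-izt_{n+1}}y_n$ obey
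\begin{equation}\label{eq:variation}
 \wt w_n=\Pi_{n,j}\wt w_{n+j}-\sum_{l=1}^j\Pi_{n,l}\,\wt y_{n+l-1}.
\end{equation}

\begin{lemma}\label{lem:short}
Let $k_0=\lfloor W\Lambda^{-12}\rfloor$. With overwhelming probability the
following hold for every $n$.
\begin{enumerate}
\item[(i)] If $|\omega|\le\omega_1$, then $\norm{\Pi_{n,j}}\le2$ for
$j\le k_0$, and
\begin{equation}\label{eq:reflection}
 \frac1{k_0}\sum_{j=1}^{k_0}|(\Pi_{n-j,j})_{21}|^2
 \gtrsim\Lambda^{-14}\frac{|z|^2}{\kappa^2}.
\end{equation}
\item[(ii)] If $|\omega|\le\omega_0$ and $j\le\ell$, then
\begin{equation}\label{eq:row}
 |(\Pi_{n,j})_{12}|\lel|z|\sqrt W,\qquad
 |(\Pi_{n,j})_{11}-1-\nu z^2j|\lel L^{-\delta}|z|^2\ell .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\omega$ first. Put $\Delta=\operatorname{diag}(1,e^{2iz})$, which has
norm one, and
$\Gamma=\left(\begin{smallmatrix}0&1\\-1&2\end{smallmatrix}\right)$.
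From \eqref{eq:M} and $m_n=\theta_n^2-\xi_n^2$,
\begin{equation}\label{eq:onestep}
\begin{aligned}
 e^{iz\theta_n}M_n(z)^{-1}&=\Delta+iz\xi_n\Gamma+O(|z|^2),\\
 \bigl(e^{iz\theta_n}M_n(z)^{-1}\bigr)_{11}
 &=1+\tfrac12z^2\xi_n^2+O(|z|^3).
\end{aligned}
\end{equation}
Thus
\begin{equation}\label{eq:duhamel}
 \Pi_{n,j}=\Delta^j+\sum_{l=0}^{j-1}
 \Pi_{n,l}\bigl(iz\xi_{n+l}\Gamma+O(|z|^2)\bigr)\Delta^{j-1-l}.
\end{equation}
In both cases of the lemma, $|z|^2j\le2\Lambda^{-8}$. Apply
\eqref{eq:azuma} to each entry, truncating the terms with
$\norm{\Pi_{n,l}}>2$. Induction on $j$ shows that the truncation is never
active and that
\begin{equation}\label{eq:first}
 \norm{\Pi_{n,j}-\Delta^j}\lesssim\Lambda|z|\sqrt j=o(1).
\end{equation}
This is the stopping argument of \cite[Lemma~4.1]{NX}.

For (i), substitute \eqref{eq:first} into \eqref{eq:duhamel} and use
\eqref{eq:azuma} again. We obtain
\[
 (\Pi_{n-j,j})_{21}=-ize^{2izj}Y_j+O(\Lambda^2|z|^2k_0),\qquad
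 Y_j=\sum_{l=1}^j\xi_{n-l}e^{-2izl}.
\]
All exponentials here have modulus between $1/2$ and $2$. Let
$k=\lfloor k_0\Lambda^{-2}\rfloor$. An increment $Y_{j+k}-Y_j$ has second
absolute moment comparable to $k$ and fourth absolute moment $O(k^2)$. By
the Paley--Zygmund inequality, its modulus exceeds $c\sqrt k$ with
probability at least $c$. The counting bound gives
$\sum_{j\le k_0}|Y_j|^2\gtrsim k_0k$. The root mean square of the main
term is therefore at least $c\Lambda^{-1}|z|\sqrt{k_0}$, while the error
is $O(\Lambda^{-2}|z|\sqrt{k_0})$. This proves \eqref{eq:reflection}.

For (ii), let $(\alpha_j,\gamma_j)$ be the first row of $\Pi_{n,j}$. In
the $(1,2)$ entry of \eqref{eq:duhamel}, the $l$th term carries a factor
of modulus $e^{-2\eta(j-1-l)}$. Hence \eqref{eq:azuma} gives
$|\gamma_j|\lesssim\Lambda|z|\sqrt W+|z|^2W\lel|z|\sqrt W$. By
\eqref{eq:first}, $|\alpha_j-1|+|\gamma_j|\lesssim\Lambda L^{-\delta}$.
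Then \eqref{eq:onestep} yields
\[
 \alpha_{j+1}-\alpha_j=\tfrac12z^2\xi_{n+j}^2-iz\xi_{n+j}\gamma_j
 +O(\Lambda L^{-\delta}|z|^2).
\]
By \eqref{eq:azuma}, the first terms sum to
$\nu z^2j+O(\Lambda|z|^2\sqrt\ell)$ and the second to
$O(\Lambda^2|z|^2\sqrt{W\ell})$. This proves \eqref{eq:row}.

Finally, take a union bound over $n$, $j$, and a net of frequencies of
mesh $L^{-20}$. At a net point all partial products have norm $1+o(1)$.
Variation of constants shows that moving to a nearby frequency changes
them by $O(\ell L^{-20})$, which affects none of the bounds.
\end{proof}

\subsection{Energy flux beyond the localization length}
For real $\omega\ne0$, let $\gamma(\omega)$ be the Lyapunov exponent of
the matrices $M_n(\omega)$. It is that of the recurrence
$v_{n+1}+v_{n-1}=(2-\omega^2m_n)v_n$. Under \eqref{eq:law} it is positive
\cite{Furstenberg} and continuous \cite{FK} for $\omega\ne0$. Moreover,
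$\gamma(\omega)/\omega^2\to\Var(m_0)/8$ as $\omega\to0$; see \cite{MI} and
\cite[Theorem~14.6]{PF}. We use only the consequence that, for every
finite $\omega_*$, there is $c>0$ with
\begin{equation}\label{eq:lyapunov}
 \gamma(\omega)\ge c\,\omega^2\qquad(0<|\omega|\le\omega_*).
\end{equation}

\begin{lemma}\label{lem:flux}
Given $\omega_*<\infty$ and $c_0>0$, there are constants $K,C$ such that
the following holds with overwhelming probability. Let
$\omega_1\le|\omega|\le\omega_*$ and $k=K\lceil\omega^{-2}\rceil$, and let
$\mathcal B$ be an interval with
$\Lambda^2k\le|\mathcal B|\le3\Lambda^2k$. Every solution of
$w_{n+1}=M_n(\omega)w_n+y_n$, $n\in\mathcal B$, with arbitrary $y$,
satisfies
\begin{equation}\label{eq:flux}
 \sum_{n\in\mathcal B}|J(w_n)|\le c_0\sum_{n\in\mathcal B}|w_n|^2
 +C|\mathcal B|^2\sum_{n\in\mathcal B}|y_n|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Write $\Phi_{n,j}=M_{n+j-1}(\omega)\cdots M_n(\omega)$. Since $\E\xi_n=0$,
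\eqref{eq:M} gives $\E M_n^*M_n\le(1+C\omega^2)I$. Thus, in the Frobenius
norm, $(1+C\omega^2)^{-j}\norm{\Phi_{n,j}}_F^2$ is a supermartingale, and
\begin{equation}\label{eq:maximal}
 \Prob\bigl(\max_{j\le k}\norm{\Phi_{n,j}}>x\bigr)\le2e^{CK}x^{-2}.
\end{equation}
The nonnegative variable $\log\norm{\Phi_{n,k}}$ therefore has second
moment $O(K^2)$. Its mean is at least $k\gamma(\omega)\ge cK$, by
subadditivity and \eqref{eq:lyapunov}. By Paley--Zygmund,
$\norm{\Phi_{n,k}}\ge K_1:=e^{cK/2}$ with probability at least $2p$, where
$p>0$ does not depend on $K$ or $\omega$. Choose $K_2$ so that
\eqref{eq:maximal} is at most $p$ for $x=K_2$.

Call $n$ good if $n,n+k\in\mathcal B$, $\norm{\Phi_{n,k}}\ge K_1/2$, and
$\max_{j\le k}\norm{\Phi_{n,j}}\le2K_2$. The counting bound gives at least
$p|\mathcal B|/4$ good sites. For each $k$, apply it on a net of mesh
$L^{-20}$ in the corresponding set of frequencies. The factors of two in
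the definition then make the conclusion valid for all $\omega$.

For $\Phi\in\mathrm{SU}(1,1)$ and $w\in\C^2$ one has
\begin{equation}\label{eq:wronskian}
 \norm\Phi\,|J(w)|\le2|w|\,|\Phi w| .
\end{equation}
To see this, let $\mathcal W(w)$ be the matrix with columns $w$ and
$(\overline{w^{(2)}},\overline{w^{(1)}})^t$. Its determinant is $J(w)$,
its norm is at most $\sqrt2|w|$, and
$\Phi\mathcal W(w)=\mathcal W(\Phi w)$. If $J(w)\ne0$, solve for $\Phi$.

Let $|w|_2$ and $|y|_2$ denote the norms in $\ell^2(\mathcal B)$. At a
good site, variation of constants gives
$|\Phi_{n,k}w_n-w_{n+k}|\le4K_2^2\sqrt k\,|y|_2$. Summing
\eqref{eq:wronskian} over the good sites yields
\[
 |\mathcal B|\min_{\mathcal B}|J(w_n)|
 \le\frac{32}{pK_1}|w|_2^2+C|\mathcal B|k\,|y|_2^2 .
\]
Since $M_n(\omega)$ preserves $J$, the oscillation of $J(w_n)$ on
$\mathcal B$ is at most $C|w|_2|y|_2+|y|_2^2$. Choose $K$ so that
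$32/(pK_1)\le c_0/2$ and apply Young's inequality.
\end{proof}

In the next section $\omega_*$ and $c_0$ are chosen depending only on the
law. By Borel--Cantelli, almost surely, \eqref{eq:walk} and the
conclusions of Lemmas~\ref{lem:short} and~\ref{lem:flux} hold for every
rational $\delta\in(0,1/42)$ and all large $L$. We fix such masses. The
rest of the argument is deterministic.

\section{Radiation bounds in the moving frame}
\label{sec:radiation}
We now bound $D$ by the initial energy and the cubic quantity
\[
 \mathcal C=\sum_n\varphi_n\int e^{-2\eta t}|u_n|^3\,dt .
\]
The energy identity produces the quadratic form
\begin{equation}\label{eq:Q}
 \mathcal Q(\omega)=2\sum_{n\in\mathcal I}\varphi_n
 \bigl(\theta_n|\wh B_n|^2-\xi_n\re(\wh A_n\overline{\wh B_n})\bigr),
\end{equation}
which has no definite sign. Put $w_n^\circ=(\wh A_n,\wh B_n)^t$ and
\[
 q_n=\tfrac12m_n|\wh B_n-\wh A_n|^2+\tfrac12|\wh A_n+\wh B_n|^2
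 \ge m_-|w_n^\circ|^2 .
\]
Then $\mathcal Q=\sum_{\mathcal I}\varphi_n(q_n-\theta_nJ(w_n^\circ))$
compares the energy with its flux.

\subsection{The weighted energy identity}
\begin{lemma}\label{lem:identity}
There is $c_1>0$, depending only on the law, such that
\[
 \frac1{2\pi}\int\mathcal Q\,d\omega
 +c_1\norm{(\lambda_n/\eta)^{1/2}(A,B)}^2
 \le C\bigl(W\En+\mathcal C+L^{-2\delta}D^2\bigr).
\]
\end{lemma}
\begin{proof}
Multiply \eqref{eq:current} by $\varphi_{n+1}\chi^2e^{-2\eta t}$, sum, and
integrate. By \eqref{eq:energy},
\[
 \sum_n\int e^{-2\eta t}\chi^2
 \bigl(2\eta\varphi_{n+1}e_n-(\varphi_{n+1}-\varphi_n)J_n\bigr)dt
 =\sum_n\varphi_{n+1}\int e^{-2\eta t}(\chi^2)'e_n\,dt\lesssim\En .
\]
We have $V(r_n)=\frac12f_n^2+O(|f_n|^3)$. Also
$\varphi_{n+1}-\varphi_n=(2\eta\theta_n-\lambda_n+O(\eta^2))\varphi_n$ on
$\mathcal I$, and this difference vanishes elsewhere. After division by
$2\eta$, Plancherel's theorem gives
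\begin{multline*}
 \frac1{2\pi}\int\Bigl(\mathcal Q
 +\sum_{n\in\mathcal I}\frac{\lambda_n}{2\eta}\varphi_nJ(w_n^\circ)
 +\sum_{n\notin\mathcal I}\varphi_nq_n\Bigr)d\omega\\
 \lesssim W\En+\eta\norm{(A,B)}^2
 +\sum_n\varphi_n\int e^{-2\eta t}\chi^2|f_n|^3\,dt .
\end{multline*}
On $\mathcal I$, write $J(w_n^\circ)=|w_n^\circ|^2-2|\wh B_n|^2$ and use
$\lambda_n/\eta\le L^{-2\delta}$. Outside $\mathcal I$, use
$\lambda_n/\eta\le1+m_+$. By \eqref{eq:full},
$\eta\norm{(A,B)}^2\le L^{-2\delta}D^2$. Finally, with $d_n$ from the
proof of Lemma~\ref{lem:forced},
$\chi^2|f_n|^3\lesssim|u_{n+1}|^3+\sqrt\En\,d_n^2$ and
$\sqrt\En\norm d^2\lesssim L^{-2\delta}D^2$.
\end{proof}

\subsection{Observation of the low frequencies}
Put $D_1=D+\norm Z$. The next lemma shows that, at low frequency, the
mixed term in \eqref{eq:Q} averages out and the left-moving wave controls
the derivative of the right-moving one.

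\begin{lemma}\label{lem:low}
One has
\begin{gather}
 \int_{|\omega|\le\omega_1}\Bigl|\sum_{n\in\mathcal I}\varphi_n\xi_n
 \re(\wh A_n\overline{\wh B_n})\Bigr|\,d\omega\lel L^{-\delta/2}D_1^2,
 \label{eq:mixed}\\
 \norm{\mathbf1_{|\omega|\le\omega_1}\mathbf1_{\mathcal I}\,
 \kappa^{-1}z\wh A}\lel\norm B+\norm Z .\label{eq:observation}
\end{gather}
\end{lemma}
\begin{proof}
In this proof all norms are restricted to $|\omega|\le\omega_1$. By
Lemma~\ref{lem:forced}, \eqref{eq:D} and \eqref{eq:full},
\begin{equation}\label{eq:lownorms}
 \norm{w^{(2)}}\lesssim D_1,\quad\norm{zw}\lel\kappa D_1,\quad
 \norm w\lesssim L^{(1-\delta)/2}D_1,\quad\norm y\lel\eta\norm Z .
\end{equation}
Since $|w_n-w_n^\circ|\le|z|Z_n$, replacing $w^\circ$ by $w$ in
\eqref{eq:mixed} causes an error $\lel\kappa D_1^2$. Set
\begin{gather*}
 X_n=\varphi_n\re(w_n^{(1)}\overline{w_n^{(2)}}),\qquad
 Y_n=\varphi_n|w_n^{(1)}|^2,\\
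 \mathcal R_n=\varphi_n\bigl(|zw_n||w_n^{(2)}|+|zw_n|^2
 +|y_n||w_n|+|y_n|^2\bigr).
\end{gather*}
Because $\re(iz)=-\eta$, the transfer equation and \eqref{eq:M} give
\begin{equation}\label{eq:XY}
 X_{n+1}-X_n=-\eta\xi_nY_n+O(\mathcal R_n),\qquad
 |Y_{n+1}-Y_n|\lesssim\eta Y_n+\mathcal R_n .
\end{equation}

Partition $\mathcal I$ into intervals of lengths between $L$ and $2L$. Let
$\bar\xi_n$ be the mean of $\xi$ on the interval containing $n$. Let
$\Xi_{n+1}-\Xi_n=\xi_n-\bar\xi_n$, with $\Xi$ vanishing at the first site
of each interval and at the site following the last one. By
\eqref{eq:walk}, $|\bar\xi_n|\lel L^{-1/2}$ and $|\Xi_n|\lel L^{1/2}$.
Summation by parts has no boundary terms, so
\[
 \sum_{\mathcal I}\xi_nX_n=\sum_{\mathcal I}\bar\xi_nX_n
 +\eta\sum_{\mathcal I}\Xi_{n+1}\xi_nY_n
 +O\Bigl(\Lambda\sqrt L\sum_{\mathcal I}\mathcal R_n\Bigr).
\]
Now $\Xi_{n+1}\xi_n=\frac12(\Xi_{n+1}^2-\Xi_n^2)+O(\Lambda^2)$. Sum by
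parts once more, and use \eqref{eq:XY} and $\eta L\le1$. This gives
\[
 \Bigl|\sum_{\mathcal I}\xi_nX_n\Bigr|
 \lel\sum_{\mathcal I}\bigl(L^{-1/2}|X_n|+\eta Y_n
 +\sqrt L\,\mathcal R_n\bigr).
\]
After integration, each term is $\lel L^{-\delta/2}D_1^2$ by
\eqref{eq:lownorms} and $\kappa\sqrt L=L^{-\delta/2}$. This proves
\eqref{eq:mixed}.

For \eqref{eq:observation}, take the second row of \eqref{eq:variation}
between the sites $n-j$ and $n$, where $j\le k_0\le W$. By
Lemma~\ref{lem:short}(i),
\[
 |(\Pi_{n-j,j})_{21}|\,|w_n^{(1)}|
 \lesssim|w_{n-j}^{(2)}|+|w_n^{(2)}|+\sum_{l=1}^{k_0}|y_{n-l}| .
\]
Square, average over $j$, and apply \eqref{eq:reflection}. Summing over
$n\in\mathcal I$ with the weight gives
$\norm{\mathbf1_{\mathcal I}\kappa^{-1}zw^{(1)}}
\lel\norm{w^{(2)}}+k_0\norm y$. Returning to $w^\circ$ proves
\eqref{eq:observation}.
\end{proof}

\subsection{Frequency integration}
\begin{proposition}\label{prop:radiation}
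One has $D^2\lel W^2\En/L+\mathcal C$.
\end{proposition}
\begin{proof}
The second equation in \eqref{eq:chain} gives
$|z|m_n|\wh{\chi v_n}|\le|\wh{\chi f_n}|+|\wh{\chi f_{n-1}}|+|\wh S_n|$.
For $|\omega|>\omega_*$ it follows that
\[
 |J(w_n^\circ)|\le|\wh{\chi f_{n-1}}|\,|\wh{\chi v_n}|
 \le C\omega_*^{-1}\bigl(|w_n^\circ|^2+|w_{n+1}^\circ|^2+Z_n^2\bigr),
\]
with $C$ depending only on the law. Let $n'$ be the first site to the
right of $\mathcal I$. Fix $\omega_*$ so large that, for
$|\omega|>\omega_*$,
\begin{equation}\label{eq:Qhigh}
 \mathcal Q(\omega)\ge\frac{m_-}2\sum_{\mathcal I}\varphi_n|w_n^\circ|^2
 -\frac{c_1}2\varphi_{n'}|w_{n'}^\circ|^2
 -C\Lambda^4\sum_n\varphi_nZ_n^2 .
\end{equation}

For $\omega_1<|\omega|\le\omega_*$, partition $\mathcal I$ into intervals
as in Lemma~\ref{lem:flux}. Their lengths satisfy
$|\mathcal B|\lesssim\Lambda^2\omega^{-2}\le\Lambda^{-2}W$, so $\varphi$
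varies by a factor at most two on each. Apply \eqref{eq:flux} with the
forcing
\[
 y_n+\bigl(M_n(z)-M_n(\omega)\bigr)w_n=O(\omega^2Z_n+\eta|w_n|).
\]
Since $\eta|\mathcal B|=o(1)$ and $|w_n-w_n^\circ|\lesssim Z_n$, we obtain
\eqref{eq:Qhigh} in this range too, once $c_0$ is small in terms of the
law.

For $|\omega|\le\omega_1$, use \eqref{eq:Q}, the bound $\theta_n\ge1/2$,
and \eqref{eq:mixed}. Outside $\mathcal I$, and in particular at $n'$, we
have $\lambda_n/\eta\ge1$. Lemma~\ref{lem:identity} therefore yields
\[
 \norm B^2+\norm{\mathbf1_{|\omega|>\omega_1}\wh A}^2
 +\norm{(\lambda_n/\eta)^{1/2}(A,B)}^2
 \lel W\En+\mathcal C+L^{-\delta/2}D^2+\norm Z^2 .
\]
By \eqref{eq:observation}, the same bound holds for $D^2$. Insert
\eqref{eq:Z} and absorb the multiples of $D^2$, which is finite.
\end{proof}

\section{The effective equation and the cubic flux}
\label{sec:effective}
We now use position as the evolution variable and the retarded time
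$s=t-t_n$ as the space variable. For real $x\in[-2\ell,n_*+\ell]$, define
\begin{equation}\label{eq:U}
 U(x,s)=\frac1\ell\int_x^{x+\ell}
 u_{\lfloor x'\rfloor}(s+t_{\lfloor x'\rfloor})\,dx' .
\end{equation}
For functions of $(x,s)$ we write $\norm F^2=\iint e^{-2\eta s}F^2\,ds\,dx$,
with $x$ in this range. Since $\varphi_n\asymp e^{2\eta t_n}$ on
$\mathcal I$, this is comparable to the earlier norm on the same sites. A
tilde denotes the transform in retarded time, $\wt F_n=e^{-izt_n}\wh F_n$.

Lemma~\ref{lem:filter} and \eqref{eq:full} give
\begin{equation}\label{eq:Ubounds}
\begin{gathered}
 |U|\lesssim\mu\kappa,\qquad\norm{U_s}\lesssim\kappa D,\qquad
 \norm U^2\lesssim T\eta D^2,\\
 \sup_{x,s_0}\int_{s_0}^{s_0+W}U(x,s)^2\,ds\lesssim\En .
\end{gathered}
\end{equation}
For the last bound, apply Jensen's inequality in \eqref{eq:U}. The times
involved lie in an interval of length $O(\ell)$, and at each of them
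$\sum_nu_n^2\lesssim\En$.

\subsection{The forced Burgers equation}
The initial data enter through
\[
 \Theta_k=\tfrac12\bigl(S_{k-1}^{(1)}-S_{k-1}^{(2)}\bigr)
 \mathbf1_{|k|\le\ell/2},\qquad
 F(x,s)=\frac1\ell\sum_{k=\lfloor x\rfloor+1}^{\lfloor x\rfloor+\ell}
 (P\Theta_k)(s+t_k).
\]
Note that $F=0$ for $x\ge\ell$.

\begin{proposition}\label{prop:effective}
There is a real function $g$ with $\norm g\lel L^{-\delta}\kappa D$ such
that
\begin{equation}\label{eq:effective}
 U_x=\bigl(\nu U_s+\tfrac12N(U)+g\bigr)_s+F .
\end{equation}
Moreover, uniformly for $0\le j\le\ell$,
\begin{equation}\label{eq:uU}
 \norm{u_{\lfloor x\rfloor+j}(s+t_{\lfloor x\rfloor+j})-U(x,s)}
 \lel L^{2\delta}D .
\end{equation}
\end{proposition}
\begin{proof}
Let $n=\lfloor x\rfloor$, and first take $|\omega|\le\omega_0$. Then
$|z|\le\kappa$ and $|z|\ell\lesssim\sqrt W$. By \eqref{eq:row}, the first
row of each $\Pi_{n,l}$ differs from $(1,0)$ by $\lel|z|\sqrt W$. Insert
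\eqref{eq:y} and \eqref{eq:row} into the first row of
\eqref{eq:variation}. For $1\le j\le\ell$ we obtain
\begin{equation}\label{eq:block}
 \wt A_{n+j}-\wt A_n=-\nu z^2j\,\wt A_{n+j}
 +\sum_{k=n+1}^{n+j}\Bigl(-\frac{iz}2\wt{N(u_k)}+\wt\Theta_k\Bigr)
 +z\ell\,\rho_{n,j},
\end{equation}
where
\begin{align*}
 |\rho_{n,j}|\lel{}&L^{-\delta}|z\wt A_{n+j}|
 +L^{-2\delta}\kappa|\wt B_{n+j}|
 +\ell^{-1}\bigl(|\wt G_n|+|\wt G_{n+j}|\bigr)\\
 &+\frac1\ell\sum_{k=n}^{n+j}\Bigl(\kappa|\wt G_k|
 +\sqrt W\,|z\wt{N(u_k)}|
 +\bigl(\sqrt W+W\mathbf1_{|k|\ge\ell/3}\bigr)|\wt S_k|\Bigr).
\end{align*}
The last indicator accounts for the truncation in $\Theta$, using
$|z|^{-1}\le W$. By \eqref{eq:S}, its contribution is smaller than every
power of $L$. Young's convolution inequality and \eqref{eq:S} also give
\begin{equation}\label{eq:Saverage}
 \Bigl\lVert\frac1\ell\sum_{k=n}^{n+\ell}|\wt S_k|\Bigr\rVert
 \lel\sqrt{\En/\ell}\le L^{-\delta}\eta D .
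\end{equation}
With Lemmas~\ref{lem:filter} and~\ref{lem:forced}, this shows that
$\norm{\mathbf1_{|\omega|\le\omega_0}\rho_{n,j}}\lel L^{-\delta}\kappa D$.

Estimating each term on the right of \eqref{eq:block} now gives the first
of the bounds
\begin{equation}\label{eq:differences}
 \norm{\mathbf1_{|\omega|\le\omega_0}(\wt A_{n+j}-\wt A_n)}
 \lel L^\delta D,\qquad
 \norm{\mathbf1_{|\omega|>\omega_0}\wt A_{n+j}}\lesssim L^{2\delta}D .
\end{equation}
The second follows from \eqref{eq:D}. Together they imply \eqref{eq:uU}.

Define $g$ by
$\wh g=(\wh U_x-\wh F)/(-iz)+i\nu z\wh U-\frac12\wh{N(U)}$, where hats
denote transforms in $s$. Then \eqref{eq:effective} holds. Since
$\wh U_x=\ell^{-1}\wh P(\wt A_{n+\ell}-\wt A_n)$, equation
\eqref{eq:block} with $j=\ell$ gives, for $|\omega|\le\omega_0$,
\[
 |\wh g|\le|\rho_{n,\ell}|+\nu|z|\,|\wt u_{n+\ell}-\wh U|
 +\frac1\ell\sum_{k=n+1}^{n+\ell}\bigl|\wh P\,\wt{N(u_k)}-\wh{N(U)}\bigr| .
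\]
The middle term has norm $\lel\Omega L^\delta D=L^{-3\delta}\kappa D$, by
$|z\wh P|\le\Omega$ and \eqref{eq:differences}. In the last term, removing
$\wh P$ costs
$O(\Omega^{-1}\norm{\partial_tN(u)})=O(L^{-6\delta}\kappa D)$. The
remaining difference has norm $\lel\mu\kappa L^{2\delta}D$ by
\eqref{eq:uU}.

For $|\omega|>\omega_0$, we have $|\wh P|\le L^{-4\delta}$ and
$|z\wh P|\le L^{-6\delta}\kappa$. We bound the four terms of $\wh g$
separately, using \eqref{eq:Saverage}, \eqref{eq:differences} and
\eqref{eq:Ubounds}. On this range of frequencies,
\begin{align*}
 \norm{\wh U_x/z}&\lesssim L^{-2\delta}\kappa D,&
 \norm{\wh F/z}&\lel L^{-3\delta}\kappa D,\\
 \norm{z\wh U}&\lesssim L^{-4\delta}\kappa D,&
 \norm{\wh{N(U)}}&\lesssim\mu\eta D/\omega_0\le L^{-8\delta}\kappa D .
\end{align*}
This completes the bound on $g$.
\end{proof}

\subsection{Closing the estimate}
The uniform bound on $u$ is too weak to absorb $\mathcal C$ in
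Proposition~\ref{prop:radiation}. We use instead the gain of integrability
that the quadratic flux gives to \eqref{eq:effective}.

\begin{proposition}\label{prop:closure}
One has $D^2\lel W^2\En/L$. Consequently,
\begin{equation}\label{eq:final}
 \norm g^2\lel L^{-\delta}\En,\qquad\norm{U_s}^2\lel L^\delta\En,
\end{equation}
and
\begin{equation}\label{eq:remainder}
 \norm B^2+\norm{A_{\lfloor x\rfloor}(s+t_{\lfloor x\rfloor})-U(x,s)}^2
 =o(T\En).
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal K$ be convolution in $s$ with
$\eta e^{-\eta s}\mathbf1_{s>0}$. It is a contraction for our norm. Put
$H=\eta^{-1}\mathcal KU$, $\psi=\nu U_s+g$, and $H_*=\sqrt{\En W}\ge1$. By
\eqref{eq:Ubounds} and Proposition~\ref{prop:effective},
\[
 |H|\lesssim H_*,\qquad\mathcal K(U^2)\lesssim\eta\En,\qquad
 \norm\psi\lesssim\kappa D .
\]
For $x\ge\ell$, equation \eqref{eq:effective} gives
\[
 H_s=U-\eta H,\qquad H_x=(1-\mathcal K)\bigl(\psi+\tfrac12N(U)\bigr).
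\]
Let $N_1(U)=\int_0^UfN'(f)\,df=\frac23\beta U^3+O(U^4)$. Integration by
parts in $s$ yields
\begin{multline}\label{eq:interaction}
 \frac d{dx}\int e^{-2\eta s}HU^2\,ds
 =\int e^{-2\eta s}\Bigl[\tfrac12U^2N(U)-UN_1(U)+3\eta HN_1(U)\\
 -\tfrac12U^2\mathcal KN(U)+U^2(1-\mathcal K)\psi
 -2\psi\bigl(U^2-3\eta HU+HU_s\bigr)\Bigr]ds .
\end{multline}
This is justified because $U$ and $H$ are bounded, while $U$, $U_s$, $U_x$
and $\psi$ have finite norm. The first two terms in the bracket add up to
$-\frac\beta6U^4(1+o(1))$.

Let $\zeta(x)$ equal one on $[2\ell,n_*]$, vanish outside
$[\ell,n_*+\ell]$, and be linear in between. Set
$Q_k=\iint\zeta e^{-2\eta s}|U|^k$. Multiply \eqref{eq:interaction} by
$\zeta$ and integrate in $x$. Where $\zeta'\ne0$, the average
\eqref{eq:U} involves only sites with $\lambda_n=1/\ell$. Hence
$\iint|\zeta'|e^{-2\eta s}U^2\lesssim\eta D^2$, and
\[
 Q_4\lesssim H_*\eta D^2+H_*\eta Q_3+\eta\En\norm U^2
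 +Q_4^{1/2}\norm\psi+H_*\norm\psi\bigl(\eta\norm U+\norm{U_s}\bigr).
\]
By \eqref{eq:relations}, $\eta\En T\le H_*$ and $\eta^2T\le1$. Thus
$Q_4\lesssim H_*\eta(D^2+Q_3)$. Cauchy--Schwarz now gives
\[
 Q_3^2\le Q_4\norm U^2\lesssim H_*\eta^2T\,D^2(D^2+Q_3)
 =L^{-3\delta/2}D^2(D^2+Q_3),
\]
and so $Q_3\lesssim L^{-3\delta/4}D^2$.

In $\mathcal C$, the sites $3\ell<n<n_*$ contribute
$\lel Q_3+\mu\kappa L^{4\delta}D^2$, by \eqref{eq:uU} and the uniform
bounds on $u$ and $U$. At all other sites
$\lambda_n/\eta\gtrsim L^{-2\delta}$, so they contribute
$O(\mu\kappa L^{2\delta}D^2)$. Therefore
$\mathcal C\lel L^{-3\delta/4}D^2$, and Proposition~\ref{prop:radiation}
gives the bound on $D$. It says that $\kappa^2D^2\lel L^\delta\En$, which
proves \eqref{eq:final}. By Lemma~\ref{lem:filter} and \eqref{eq:uU}, the
left side of \eqref{eq:remainder} is
$\lel L^{8\delta}D^2\lel L^{1+10\delta}\En$, and $10\delta<\alpha$.
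\end{proof}

\section{The inviscid limit and entropy solutions}
\label{sec:limit}
A forcing that merely tends to zero can sustain a shock that violates the
entropy condition. The bound \eqref{eq:final} is stronger. After
rescaling, it makes the squared norm of the forcing small compared with
the viscosity.

\subsection{Vanishing viscosity with a forcing}
\begin{lemma}\label{lem:inviscid}
Let $\nu_L\downarrow0$. Let $p_L$ be continuous on $[0,\tau_*]\times\R$,
with $\partial_Xp_L\in L^2_{\rm loc}$, and suppose that
\[
 \partial_\tau p_L+\partial_X(q_L+g_L)=\nu_L\partial_X^2p_L,\qquad
 |q_L-\tfrac12p_L^2|\le o(1)\,p_L^2
\]
with a uniform $o(1)$. Assume that there is $C_0$ such that, for every
$K$,
\[
 \limsup_L\,\sup_\tau\int_{-K}^Kp_L^2\,dX\le C_0,\qquad
 \nu_L^{-1}\int_0^{\tau_*}\!\!\int_{-K}^Kg_L^2\,dX\,d\tau\to0 .
\]
If $p_L(0,\cdot)$ converges in distributions to a compactly supported
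$p_0\in L^2$, then $p_L$ converges in $L^2_{\rm loc}([0,\tau_*]\times\R)$
to the function $p$ in \eqref{eq:hopflax}.
\end{lemma}
\begin{proof}
We use two standard facts. First, a bounded uniformly continuous viscosity
solution of $h_\tau+\frac12h_X^2=0$ is determined by its initial value
\cite{CEL}. Second, \eqref{eq:hopflax} is such a solution; it is locally
Lipschitz for $\tau>0$ and solves the equation almost everywhere. For
Lipschitz initial values see \cite[Sections~3.3 and~10.3]{Evans}. The
general case follows by uniform approximation, since the Lipschitz
constant for $\tau>0$ depends only on $\tau$ and $\sup|h(0,\cdot)|$.

Define $h_L$ by
\[
 \partial_Xh_L=p_L,\qquad
 \partial_\tau h_L=\nu_L\partial_Xp_L-q_L-g_L ,
\]
with $h_L(0,\cdot)$ vanishing at a fixed point to the left of the support
of $p_0$. On each compact set, for large $L$, it is H\"older continuous in
$X$ with exponent $1/2$ and constant $C$. Its mollification in $X$ at
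scale $r$ changes by at most $C|\tau-\tau'|/r+o(1)$ between times $\tau$
and $\tau'$. Here $C$ depends only on $C_0$. Hence every subsequence has a
further subsequence that converges locally uniformly. The limit $h$ is
bounded and uniformly continuous, and $h(0,X)=\int_{-\infty}^Xp_0$.

By weak lower semicontinuity, $h_\tau+\frac12h_X^2\le0$ in distributions.
By Jensen's inequality the mollifications of $h$ are classical
subsolutions, so $h$ is a viscosity subsolution.

Suppose that $h$ is not a supersolution. Then there are a smooth $\phi$
and a point $(\tau_0,X_0)$, with $0<\tau_0<\tau_*$, such that on some
rectangle $[\tau_0-r,\tau_0]\times[X_0-r,X_0+r]$
\[
 \phi_\tau+\tfrac12\phi_X^2<0,\qquad
 \phi\le h\ \text{ with equality exactly at }(\tau_0,X_0).
\]
Choose $c_L\to1$ with $q_L\le\frac12c_Lp_L^2$. For large $L$, the function
$v=\phi-h_L$ satisfies
$v_\tau\le\nu_Lv_{XX}+\frac12c_Lv_X^2-c_L\phi_Xv_X+g_L$ on the rectangle.
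Its Hopf--Cole transform $\Psi=\exp(c_Lv/(2\nu_L))$ thus obeys
\[
 \Psi_\tau\le\nu_L\Psi_{XX}-c_L\phi_X\Psi_X+\frac{c_L}{2\nu_L}g_L\Psi .
\]
Take a smooth $\zeta(X)$ supported in $(X_0-r,X_0+r)$ and equal to one
near $X_0$. Put $Y=\int\zeta^2\Psi^2\,dX$ and
$Y_1=\int((\zeta\Psi)_X)^2\,dX$. There is $c>0$ such that, for large $L$,
$\Psi^2\le e^{-c/\nu_L}$ on the support of $\zeta'$ and at time
$\tau_0-r$. Multiplication by $2\zeta^2\Psi$ gives
\[
 Y'\le-2\nu_LY_1+CY+Ce^{-c/\nu_L}
 +C\nu_L^{-1}\int|g_L|\zeta^2\Psi^2\,dX .
\]
Let $\Gamma_L(\tau)=\nu_L^{-1}\int_{X_0-r}^{X_0+r}g_L^2\,dX$. Since
$\int(\zeta\Psi)^4\le2Y^{3/2}Y_1^{1/2}$, the last term is at most
\[
 C\nu_L^{-1/2}\Gamma_L^{1/2}Y^{3/4}Y_1^{1/4}
 \le2\nu_LY_1+C\nu_L^{-1}\Gamma_L^{2/3}Y .
\]
By assumption $\int\Gamma_L^{2/3}\,d\tau\to0$. Gr\"onwall's inequality
gives $Y(\tau_0)\le Ce^{(-c+o(1))/\nu_L}$. On the other hand, $v$
converges uniformly to a continuous function that vanishes at
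$(\tau_0,X_0)$, so $\liminf\nu_L\log Y(\tau_0)\ge0$. This contradiction
shows that $h$ is given by \eqref{eq:hopflax}.

It follows that $p_L\rightharpoonup p$ in $L^2_{\rm loc}$ and that
$q_L\to-h_\tau=\frac12p^2$ in distributions on $(0,\tau_*)\times\R$. Hence
$p_L^2\to p^2$ in distributions, and $p_L\to p$ strongly on compact
subsets of $(0,\tau_*)\times\R$. The uniform bound on $\int_{-K}^Kp_L^2$
extends the convergence to the two ends of the time interval.
\end{proof}

\subsection{The initial profile and the lattice fields}
\begin{lemma}\label{lem:initial}
As $L\to\infty$, $\varepsilon^{-1}U(\ell,-LX)\to u_0^+(X)$ in
distributions.
\end{lemma}
\begin{proof}
Let $\phi\in C_c^\infty(\R)$. Multiply \eqref{eq:effective} by
$\phi(-s/L)$ and integrate over $s$ and over $-2\ell\le x\le\ell$. The
term at $x=-2\ell$ vanishes, because it involves $u$ only at negative
times. By \eqref{eq:Ubounds} and \eqref{eq:final}, the flux contributes at
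most
\[
 CL^{-1}\bigl(\sqrt{\ell L}\,(\norm{U_s}+\norm g)+\ell\En\bigr)
 \lel L^{3\delta}\sqrt\En=o(\varepsilon L).
\]
Therefore
\[
 \int\phi(-s/L)U(\ell,s)\,ds
 =\sum_k\int\phi\Bigl(\frac{t_k-t}L\Bigr)(P\Theta_k)(t)\,dt
 +o(\varepsilon L).
\]
By \eqref{eq:energy}, $\sum_k\int|\Theta_k|\,dt\lesssim\varepsilon L$. On
the support of $\Theta$ we have $0\le t\le L/\Lambda$ and, by
\eqref{eq:walk}, $t_k-k=o(L)$. The kernel of $P$ has mean $2/\Omega=o(L)$.
Up to $o(\varepsilon L)$, the right side is thus
$\int\chi'(t)\Sigma(t)\,dt$, where
\[
 \Sigma(t)=\tfrac12\sum_k\phi(k/L)\bigl(r_k(t)-m_kv_k(t)\bigr).
\]
Summation by parts in \eqref{eq:chain} gives
$|\dot\Sigma|\lesssim L^{-1}\sqrt{L\En}=\varepsilon$. Hence
$\Sigma(t)=\Sigma(0)+o(\varepsilon L)$ on the support of $\chi'$. Finally,
$\Sigma(0)/(\varepsilon L)\to\int\phi u_0^+$ by \eqref{eq:data2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
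Evaluate $U$ and $g$ at $(x,s)=(\ell+\tau T,-LX)$, and set
\[
 p_L=\frac{\beta U}\varepsilon,\qquad
 q_L=\frac{\beta N(U)}{2\varepsilon^2},\qquad
 g_L=\frac{\beta g}{\varepsilon^2},\qquad
 \nu_L=\frac\nu{\varepsilon L}.
\]
Then $\nu_L\to0$ because $\alpha<1$, and \eqref{eq:effective} becomes the
equation of Lemma~\ref{lem:inviscid}. The condition on $q_L$ and the bound
on $\int_{-K}^Kp_L^2$ follow from \eqref{eq:Ubounds}, since
$W/L\to\infty$. On bounded sets of $X$ the weight $e^{-2\eta s}$ tends to
one, so \eqref{eq:final} gives
\[
 \nu_L^{-1}\int_0^{\tau_*}\!\!\int_{-K}^Kg_L^2
 \lesssim\frac{\varepsilon L}{\varepsilon^4TL}\norm g^2
 =\frac{\norm g^2}\En\to0 .
\]
Lemmas~\ref{lem:inviscid} and~\ref{lem:initial} show that
$p_L\to\beta u^+$ in $L^2_{\rm loc}$.

It remains to return to the variables of \eqref{eq:main}, namely
$t=\tau T$ and $x=\tau T+XL$. In these variables
\[
 \frac\beta\varepsilon U(x,t-t_{\lfloor x\rfloor})=p_L\circ\Phi_L(\tau,X),
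 \qquad
 \Phi_L(\tau,X)=\Bigl(\frac{x-\ell}T,\frac{t_{\lfloor x\rfloor}-t}L\Bigr).
\]
The map $\Phi_L$ is a measure-preserving bijection of the plane. It tends
to the identity locally uniformly, because \eqref{eq:walk} gives
$|t_n-n|\lel\sqrt T=L^{(1+\alpha)/2}$ for $|n|\lesssim T$. Approximating
$u^+$ by continuous functions shows that $p_L\circ\Phi_L\to\beta u^+$ in
$L^2$ on compact subsets of $(0,\tau_*)\times\R$.

Since $dx\,dt=TL\,d\tau\,dX$ and $\varepsilon^2TL=T\En$, estimate
\eqref{eq:remainder} now gives
\[
 \varepsilon^{-1}a_{\lfloor x\rfloor}(t)\to u^+,\qquad
 \varepsilon^{-1}b_{\lfloor x\rfloor}(t)\to0
\]
in the same sense. We have $v_n=b_n-a_n$ and
$r_n=(1+O(\sqrt\En))(a_{n+1}+b_{n+1})$. A shift by one site is a
translation by $1/L$ in $X$ and does not change the limit. The energy
bound \eqref{eq:energy} extends the convergence to $\tau=0$, and $\tau_*$
was arbitrary. The event fixed in Section~\ref{sec:products} does not
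depend on $\alpha$ or on the data. Intersecting it with its reflection
gives both signs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
The primitive of $p_0$ is bounded, so a minimizer in \eqref{eq:hopflax}
satisfies $|X-Y|\le C\sqrt\tau$. Since $p=(X-Y)/\tau$ almost everywhere,
$|u^\pm|\le C\tau^{-1/2}$. Also $u^\pm$ vanishes for $|X|>R+C\sqrt\tau$,
where the primitive is constant within that distance. This gives the decay
of the limit and the choice of $K$.

By Theorem~\ref{thm:main}, the rescaled squares of $r_n$ and $v_n$
converge to $(u^\pm)^2$ in $L^1((0,\tau_*)\times(-K,K))$. For each $\tau$,
\eqref{eq:walk} shows that the bounded functions
$X\mapsto m_{\lfloor\pm\tau T+XL\rfloor}$ converge weakly to one. Since
$V(r_n)=\frac12r_n^2(1+O(\sqrt\En))$, dominated convergence in $\tau$
finishes the proof.
\end{proof}

\subsection{Further questions}
The restriction $\alpha>3/4$ allows for the worst case in which all the
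energy gathers in one wavelength at frequency $\kappa$. We do not claim
that it is sharp. A shock of amplitude $\varepsilon$ should radiate at
frequency $\varepsilon$, and the localization length $\varepsilon^{-2}$ of
this radiation exceeds $L$ whenever $\alpha>1/2$. This suggests that the
theorem holds in that larger range, which is the range of small total
energy.

At fixed amplitude the radiation remains inside the wave for long times
and contributes to the pressure. A derivation of the full Euler system
would require information about its thermalization, which the present
argument does not provide.

\end{document}
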